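\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\WG}{W^{\mathrm G}}
\newcommand{\hG}{\widehat G}
\newcommand{\hA}{\widehat A}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[A two moment theorem]{A Two Moment Theorem for Elliptic and Kronecker Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Universality, symmetry crossover, elliptic ensemble, Kronecker random matrix, Lindeberg replacement, Fock space}

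\begin{abstract}
We study Hermitian matrices $A_0\otimes I+\sum_kA_k\otimes W_k$ built from $N\times N$ Wigner matrices. The coefficients have bounded size and norm, and may otherwise depend on $N$ in any way. Wherever the solution of the Dyson equation is bounded, we prove that the eigenvalues in finitely many microscopic windows can be coupled, with their labels, to those of the Gaussian model up to an error $o(1/N)$. Only two moments are matched, and no irreducibility, flatness or stability is assumed. It follows that all crossovers between the ten symmetry classes are universal, in the bulk and at both kinds of edge. In particular the local singular value statistics of real and complex elliptic matrices are universal, uniformly in the coupling $\tau$, which answers a question of Liu and Wang. The proof does not need to identify the limiting process. It shows that the fourth cumulant term in the Lindeberg replacement vanishes, by analyzing null vectors of pencils in free semicircular variables.
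\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Elliptic random matrices go back to Girko \cite{Gi}. The complex Gaussian model is
\begin{equation}\label{ell}
X=\sqrt{\tfrac{1+\tau}2}\,H_1+i\sqrt{\tfrac{1-\tau}2}\,H_2,\qquad 0\le\tau\le1,
\end{equation}
with independent GUE matrices $H_1,H_2$. Kanazawa and Kieburg \cite{KK} found that its singular values form a Pfaffian process, and Liu and Wang \cite{LW} computed the local limits. For fixed $\tau<1$ they obtained the sine and Airy kernels. As $\tau\to1$ they found two crossovers, at the soft edge when $1-\tau\asymp N^{-1/3}$ and at the hard edge when $1-\tau\asymp N^{-1}$. They asked whether the local statistics are universal, and in particular whether a four moment theorem holds \cite[Question 2]{LW}.

This is one case of a general problem. For $\tau$ near $1$, the Hermitian dilation of $X$ is a block matrix with a weakly broken symmetry. The same is true of the Pandey--Mehta ensemble \cite{PM}, of the Hermitian Wilson Dirac operator \cite{AN}, of weakly coupled blocks, and of the interpolations between the ten classes of Altland and Zirnbauer \cite{AZ}. The use of these Gaussian models in physics rests on the belief that local statistics depend on the entries only through their covariance, however weakly the symmetry is broken.

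The four moment theorem of Tao and Vu \cite{TV} compares Wigner matrices whose entries agree to fourth order. In the bulk, the passage to two moments is usually made by Dyson Brownian motion; see \cite{EY}, and \cite{BEYY} for fixed energies. Bourgade and Huang \cite{BH} recently gave another route, by characterizing the sine and Airy processes through their loop equations. Both routes use closed equations for the eigenvalues, and a general crossover model has none.

The closest results are the following. Guionnet, Huang and Wang \cite{GHW}, building on \cite{BH} and the local law of \cite{EKN}, prove sine statistics for a fixed noncomposite polynomial in Wigner matrices at all but finitely many bulk energies. They also announce a version for block Wigner matrices. Their argument needs one stability operator to be invertible and another to have a one-dimensional kernel; in a crossover such conditions typically degenerate as $N\to\infty$. Eisley and Zhang \cite{EZ} prove gap and edge universality, with polynomial rates, for the GOE--GUE crossover, whose edge had been treated for symmetric entry laws in \cite{FS}. Che and Lopatto \cite{CL} treat the least singular value for a class of matrices with correlated entries, away from any crossover.

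In this paper we prove one comparison theorem for Kronecker random matrices (the term is from \cite{AEKN}) that is uniform in the coefficients. It covers reducible and nearly reducible models, fixed energies and fixed labels, the bulk and the edges.

\subsection{Main results}

Fix $d\ge1$ and signs $\epsilon_1,\dots,\epsilon_d\in\{\pm1\}$. Let $\mathcal W$ be the real vector space of tuples $W=(W_1,\dots,W_d)$ of Hermitian $N\times N$ matrices with $W_k^t=\epsilon_kW_k$. So each $W_k$ is real symmetric or imaginary antisymmetric.

\begin{defn}
A random $W\in\mathcal W$ is a \emph{Wigner tuple} if the vectors $w_{ij}=((W_k)_{ij})_{k\le d}$, $i\le j$, are independent and centered, and
\[
\E (W_k)_{ij}(W_l)_{ji}=\frac{\delta_{kl}}N\quad(i\ne j),\qquad \E|\sqrt N w_{ij}|^p\le C_p\quad(p\ge1).
\]
The Gaussian tuple $\WG$ has independent Gaussian $W_k$, with diagonal variance $2/N$ when $\epsilon_k=1$.
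\end{defn}

The entries may be discrete and need not be identically distributed, and the $W_k$ are only assumed to be uncorrelated. A complex Wigner matrix is $(W_1+W_2)/\sqrt2$ with $\epsilon_1=-\epsilon_2$. The law of $\WG$ is invariant under simultaneous conjugation by $O(N)$.

A \emph{pencil} of size $n$ is an expression
\[
L(W)=A_0\otimes I_N+\sum_{k=1}^dA_k\otimes W_k
\]
with Hermitian $A_k\in M_n(\C)$. Put $\cS(R)=\sum_{k\ge1}A_kRA_k$. For $Z\in M_n(\C)$ with $\im Z>0$, the Dyson equation
\begin{equation}\label{dyson}
M(Z)^{-1}=A_0-Z-\cS(M(Z))
\end{equation}
has a unique solution with $\im M(Z)>0$ \cite{HRS}. Define the measure $\mu$ by $\Tr M(z)=\int(x-z)^{-1}\mu(dx)$. Eigenvalues are listed as $\lambda_1\le\lambda_2\le\cdots$, and $[x]_I$ denotes the point of a closed interval $I$ nearest to $x$.

\begin{thm}\label{main}
Fix $n,r$ and $K$. For $1\le j\le r$, let $L_j$ be a pencil of size at most $n$ and let $I_j\subset[-K,K]$ be a closed interval. Both may depend on $N$. Suppose that each pair $(L,I)=(L_j,I_j)$ satisfies
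\begin{gather}
\max_{0\le k\le d}\|A_k\|\le K,\qquad \|M(z)\|\le K\quad\text{for }\re z\in I,\ \im z\ge1/N,\label{H1}\\
|I|\to0,\qquad N\mu(I)\le N^{o(1)}.\label{H2}
\end{gather}
Then every Wigner tuple $W$ can be coupled with $\WG$ so that
\begin{equation}\label{coupling}
N\max_{j,a}\Big|\big[\lambda_a(L_j(W))\big]_{I_j}-\big[\lambda_a(L_j(\WG))\big]_{I_j}\Big|\longrightarrow0\quad\text{in probability.}
\end{equation}
\end{thm}

Condition \eqref{H2} says that the windows are microscopic. Since the coupling respects both positions and labels, it gives universality at fixed energies and for individual gaps at the same time. At a soft edge the error $o(1/N)$ is far smaller than the eigenvalue spacing. For a large family of models no hypothesis remains to be checked.

\begin{thm}\label{semi}
Let $L$ be a pencil of fixed size with $A_0=0$ and $\sum_kA_k^2=I_n$, depending arbitrarily on $N$. Let $\mathcal J\subset\{1,\dots,nN\}$ be a union of boundedly many intervals, with $|\mathcal J|\le N^{o(1)}$. Then every Wigner tuple can be coupled with $\WG$ so that
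\[
N\max_{a\in\mathcal J}\big|\lambda_a(L(W))-\lambda_a(L(\WG))\big|\longrightarrow0\quad\text{in probability.}
\]
\end{thm}

In particular, for bounded Lipschitz $f$ and any labels, $\E f(N\lambda_{a_1},\dots,N\lambda_{a_r})$ is determined up to $o(1)$ by two moments of the entries. Theorem \ref{semi} contains the crossovers listed above; see Sect.~\ref{cross}.

\begin{cor}\label{elliptic}
Let $X=\sum_kc_kW_k$, where $c_k=c_k(N)\in\C$ and $\sum_k|c_k|^2=1$. The conclusion of Theorem \ref{semi} holds for the singular values of $X$.
\end{cor}

This is Theorem \ref{semi} with $A_k=\big(\begin{smallmatrix}0&c_k\\ \bar c_k&0\end{smallmatrix}\big)$. Let $a_\pm=\sqrt{(1\pm\tau)/2}$. Complex elliptic matrices correspond to $\epsilon=(1,-1,1,-1)$ and $c=(a_+,a_+,ia_-,ia_-)/\sqrt2$, and real ones to $\epsilon=(1,-1)$ and $c=(a_+,ia_-)$. Thus, for any sequence $\tau=\tau_N$, every local limit in distribution for the singular values of the Gaussian model is also the limit for general entries. This applies to the soft edge crossover, the sine and Airy limits and the hard edge crossover in \cite[Theorems 1.5, 4.4, 4.5, 5.1]{LW}, for square matrices without spikes. It answers \cite[Question 2]{LW}, with two matching moments in place of four.

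Here is the idea of the proof. In the Lindeberg replacement of a local statistic $F$, the only terms of order one are averaged fourth derivatives in an off-diagonal entry and second derivatives in a diagonal entry. Rotation invariance expresses them through averaged derivatives $\Gamma_w$ along cycles, indexed by words $w$. Bessel's inequality gives $\sum_w|\Gamma_w|^2/|w|<\infty$. On the other hand, the gradient of $F$ is carried by approximate null vectors of the pencil, and we show that such a sequence can be this small only if it is zero. For a single Wigner matrix, this is the fact that a point mass does not belong to $H^{-1/2}$.

Several ingredients are adapted from earlier work. The divergence of the $H^{1/2}$ norm of a step function also lies behind \cite{BEYY}, and the diagonalization of trace fluctuations by cyclic words is familiar from \cite{KMS}. Our resolvent bounds combine characteristics \cite{SW} with a self-consistent comparison \cite{KY}, as in \cite{CES}. The third order terms are handled by a version of the unmatched index argument of \cite{SX}. The null vectors in Sect.~\ref{null} are finitely correlated in the sense of \cite{BJ}; compare \cite{JMS}.

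\medskip
{\bf Notation.} We identify $R\in M_n(\C)$ with $R\otimes I_N$. An operator $G$ on $\C^n\otimes\C^N$ has $n\times n$ blocks $G_{ij}$, and $\av G=N^{-1}\sum_iG_{ii}$. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$, and $\|W\|=\max_k\|W_k\|$. We write $\xi\prec\zeta$ if $\mathbb P(\|\xi\|>N^\varepsilon\zeta)\le N^{-p}$ for all $\varepsilon,p>0$ and large $N$. The constants $C_p$ are fixed and large enough for $\WG$. All estimates are uniform over Wigner tuples.

The Fock space $\mathcal F$ has an orthonormal basis $(e_w)$ indexed by words in $\{1,\dots,d\}$. Put $\Omega=e_\emptyset$, $l_ke_w=e_{kw}$, $s_k=l_k+l_k^*$ and $\omega=\langle\Omega,\cdot\,\Omega\rangle$. Then $M(Z)=(\mathrm{id}\otimes\omega)(L(s)-Z)^{-1}$ \cite{HT}. We use the standard bound $\sup_N\E\|W\|^p<\infty$, and strong convergence in the form
\begin{equation}\label{strong}
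\|Q(W)\|\le\|Q(s)\|+o(1)\quad\text{in probability and in expectation,}
\end{equation}
for each fixed polynomial $Q$ with matrix coefficients. For $\WG$ this is Schultz's theorem \cite{Sch}. By \cite[Theorem 2.6]{BvH}, applied after truncating the entries and removing the diagonal, the spectra of $L(W)$ and $L(\WG)$ are at Hausdorff distance $o(1)$ in probability for each fixed pencil. The linearization trick of \cite{HT} then gives \eqref{strong} in general.

\medskip
Sect.~\ref{gauss} proves a local law for the Gaussian model, and Sect.~\ref{comp} derives resolvent bounds for general entries. Sect.~\ref{null} treats null vectors of free pencils. Theorem \ref{main} is proved in Sect.~\ref{univ}. Theorem \ref{semi}, further examples and open questions are in Sect.~\ref{misc}.

\section{Local law for the Gaussian model}\label{gauss}

In a crossover, \eqref{dyson} can be unstable. The next estimate needs no assumption on the pencil.

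\begin{prop}\label{law}
Uniformly over all pencils of size $n$ and all $Z$ with $Y=\im Z>0$,
\[
Y^{1/2}\Big(\big\langle(L(\WG)-Z)^{-1}\big\rangle-M(Z)\Big)Y^{1/2}\prec\frac1N .
\]
\end{prop}

We first show that a small amount of extra imaginary part can be removed.

\begin{lem}\label{absorb}
Let $x=x^*$ and $Y,Y_1>0$ belong to a von Neumann algebra with a finite faithful normal trace $\Tr$, with $Y$ and $Y_1$ invertible. If $G_0=(x-iY)^{-1}$ and $G=(x-iY-iY_1)^{-1}$, then
\[
\|Y^{1/2}(G-G_0)Y^{1/2}\|_1\le10\Tr(Y_1\im G).
\]
\end{lem}

\begin{proof}
Put $a=Y^{1/2}$, $b=Y_1^{1/2}$, $\nu=\Tr(Y_1\im G)$, $T=bGb$, $U=aG_0b$ and $D=a(G-G_0)a$. Then $\|D\|\le2$. Since $\im G=G(Y+Y_1)G^*=G^*(Y+Y_1)G$, each of $\|T\|_2^2$, $\|aGb\|_2^2$ and $\|bGa\|_2^2$ is at most $\nu$. The identity $G=G_0+iG_0Y_1G$ gives
\[
D=iU\,bGa,\qquad U(1+iT)=aGb .
\]
Let $\Pi$ be the spectral projection of $|T|$ on $(\frac12,\infty)$, and let $T'=T(1-\Pi)$. Then $\Tr\Pi\le4\nu$, $\|T'\|\le\frac12$ and $U=(aGb-iUT\Pi)(1+iT')^{-1}$. Hence $D=D_1+D_2$, where $\|D_1\|_1\le2\nu$ and the range projection $P$ of $D_2$ has trace at most $4\nu$. Now use $D=PD+(1-P)D_1$.
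\end{proof}

\begin{proof}[Proof of Proposition \ref{law}]
Fix $\varepsilon\in(0,1)$ and write $M=M(Z)$, $J=\im M$. In the first two steps we assume
\begin{equation}\label{meso}
J^{1/2}YJ^{1/2}\ge N^{-1+\varepsilon}.
\end{equation}

\textbf{Step 1: The flow.} The claim is unchanged if $Z$ and all $A_k$ are multiplied on both sides by $J^{1/2}$. So we may assume $J=I$ and $Y\ge N^{-1+\varepsilon}$. The imaginary part of \eqref{dyson} then gives $Y+\cS(I)=(M^*M)^{-1}\le I$.

Let $W(t)$ be the Brownian motion in $\mathcal W$ with $W(0)=0$ and $W(1)=\WG$. Put
\[
Z_t=Z+(1-t)\cS(M),\quad Y_t=\im Z_t,\quad G=(L(W(t))-Z_t)^{-1},\quad\Delta=\av G-M .
\]
Then $\Delta=0$ at $t=0$. Let $R$ solve $\dot R=-\frac12RY_t^{-1}\cS(I)$ with $R_0=Y_0^{1/2}$. We have $R^*R=Y_t$ and $\dot R=-\frac12BR$, where $B=(R^*)^{-1}\cS(I)R^{-1}$. Since $Y\ge\cS(I)/N$,
\[
0\le B\le b_t:=(1-t+N^{-1})^{-1},\qquad\int_0^1b_t\,dt=\log(N+1).
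\]
Set $\hG=RGR^*$, $\hA_k=(R^*)^{-1}A_kR^{-1}$ and $X=NR\Delta R^*$. It\^o's formula gives $dX=\mathcal A_t(X)\,dt+d\Xi$, where
\begin{align*}
\mathcal A_t(X)&=\sum_k\av{\hG\hA_kX\hA_k\hG}-\tfrac12(BX+XB),\\
d\Xi&=\sum_k\epsilon_k\av{\hG\hA_k\hG^\flat\hA_k\hG}\,dt-N\sum_k\av{\hG(\hA_k\otimes dW_k)\hG},\qquad\Xi_0=0,
\end{align*}
and $(\hG^\flat)_{ij}=\hG_{ji}$. We stop the process when $\|\Delta\|$ reaches $N^{-\varepsilon/2}$.

\textbf{Step 2: Contraction in trace norm.} The matrix $\hG$ is the resolvent of a Hermitian matrix at the point $i$. So $\|\hG\|\le1$ and $\hG^*\hG=\hG\hG^*=\im\hG$. For $u\in\C^n$ it follows that
\begin{equation}\label{ward}
\frac1N\sum_k\|\hG\hA_k(u\otimes I_N)\|_2^2=u^*(R^*)^{-1}\cS(\im\av G)R^{-1}u\le(1+\|\Delta\|)\,u^*Bu,
\end{equation}
and the same holds with $\hG^*$ in place of $\hG$. Consequently $\|\mathcal A_t\|$, the drift of $\Xi$ and the rate of its quadratic variation are all $O(b_t)$. For the drift we use $\|\hG^\flat\hA_k\|_2=\|\hG\hA_k\|_2$. Thus $\sup_t\|\Xi_t\|\prec1$.

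For unit vectors $u,v$ put $\beta=\frac12(u^*Bu+v^*Bv)\le b_t$. By \eqref{ward} and the Cauchy--Schwarz inequality, the sum in $\mathcal A_t(uv^*)$ has trace norm at most $(1+\|\Delta\|)\beta$. Also $(1-\frac h2B)uv^*(1-\frac h2B)$ has trace norm $1-h\beta+O(h^2)$. Summing over a singular value decomposition, we get for every matrix $X'$, as $h\downarrow0$,
\[
\|X'+h\mathcal A_t(X')\|_1\le(1+hN^{-\varepsilon/2}b_t)\|X'\|_1+O(h^2).
\]
The process $X-\Xi$ has derivative $\mathcal A_t(X-\Xi)+\mathcal A_t(\Xi)$. Gronwall's inequality gives $\|X-\Xi\|_1\le C\log N\sup_t\|\Xi_t\|$. So $\sup_t\|X_t\|\prec1$ and $\sup_t\|\Delta_t\|\prec N^{-\varepsilon}$. The process is therefore stopped with probability less than any power of $N^{-1}$, and the claim follows under \eqref{meso}.

\textbf{Step 3: General $Z$.} Let $\kappa=N^{-1+\varepsilon}$. On positive definite matrices $Y_1$ consider
\[
(\Tr\otimes\,\omega)\log|L(s)-Z-iY_1|-\kappa\log\det Y_1 .
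\]
By multiplicativity of the Fuglede--Kadison determinant, the first term is at least $\log\det(Y+Y_1)$. As $0<\kappa<1$, the function tends to $+\infty$ at the boundary and at infinity, so it has a minimum. There $\im M(Z+iY_1)=\kappa Y_1^{-1}$, and hence $Z+iY_1$ satisfies \eqref{meso}.

By Step 2 and $Y_1\le Y+Y_1$, the resolvent $G$ at $Z+iY_1$ satisfies $\Tr(Y_1\im G)\prec N^\varepsilon$. The corresponding trace for $L(s)$ equals $n\kappa$. Apply Lemma \ref{absorb} to the matrix and to $L(s)$, and use $Y\le Y+Y_1$. The quantity in the proposition is then $\prec N^{-1+\varepsilon}$, and $\varepsilon$ is arbitrary.
\end{proof}

\section{Comparison and resolvent bounds}\label{comp}

Let $\partial^k_{ij}$ be the derivative in $W_k$ in the direction $e_je_i^*+\epsilon_ke_ie_j^*$, directional derivatives being extended complex linearly. The letter $D$ denotes a product of $|D|$ such derivatives. In this section $\Phi$ is a smooth function on $\mathcal W$ which is bounded by a power of $N$, as is each of its derivatives. Put
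\[
[\Phi]_\ell=N^{-1}+\sup\ \E\sup_B|D\Phi(W+B)| .
\]
The outer supremum is over Wigner tuples, over $1\le|D|\le\ell$, and over sets $V$ of at most $\ell$ indices. The inner one is over $B\in\mathcal W$ supported on $V\times V$ with entries at most $N^{-1/4}$. We call such $B$ \emph{small}.

\begin{lem}\label{taylor}
Let $\Pi$ be a monomial in the entries of $W$ that involves $q$ positions $\{i,j\}$, with multiplicities $m_1,\dots,m_q$. Let $\phi=D\Phi$, and assume that $|D|\ge1$ or that some $m_a=1$. Let $\ell=|D|+2q+2$.
\begin{enumerate}
\item[(a)] $|\E\,\Pi\phi(W)|\le CN^{-\sum_a\max(1,m_a/2)}[\Phi]_\ell$.
\item[(b)] Suppose that each position is off the diagonal, and occurs either in a single factor $(W_k)_{ij}$ or in a pair $(W_k)_{ij}(W_l)_{ji}$. Up to an error $O(N^{-q-1/2}[\Phi]_\ell)$ in $\E\,\Pi\phi$, each single factor can be replaced by $N^{-1}\partial^k_{ij}$ acting on $\phi$, and each pair by $\delta_{kl}/N$.
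\end{enumerate}
\end{lem}

\begin{proof}
Let $W^0$ be $W$ with the $q$ positions set to zero. Expand $\phi$ around $W^0$ to order $q$. The event that one of the removed entries exceeds $N^{-1/3}$ contributes less than any power of $N^{-1}$. Outside it, the derivatives in the remainder are bounded by their supremum over all values of these entries of size at most $N^{-1/3}$. This supremum is independent of the removed entries and has mean at most $2[\Phi]_\ell$. So the remainder is within the stated errors.

A Taylor term has mean zero unless every position with $m_a=1$ is differentiated, which gives (a). The increment at an off-diagonal position is $\sum_l(W_l)_{ji}\partial^l_{ij}$. So the lowest surviving term is the one in (b), evaluated at $W^0$. Restoring the entries changes the mean of a derivative by $O(N^{-1/2}[\Phi]_\ell)$.
\end{proof}

Write $\partial_{ij}^{(p)}$ for any product $\partial^{k_1}_{ij}\cdots\partial^{k_p}_{ij}$. Let $\Theta(\Phi)$ be the supremum, over Wigner tuples and all indices, of
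\begin{equation}\label{Theta}
|\E\,\partial^{(4)}_{ij}\Phi(W)|\quad(i\ne j)\qquad\text{and}\qquad|\E\,\partial^{(2)}_{ii}\Phi(W)| .
\end{equation}
Call a function \emph{even} if it is invariant under conjugation by diagonal sign matrices.

\begin{lem}\label{swap}
\begin{enumerate}
\item[(a)] Replacing boundedly many rows of $W$, and the matching columns, by independent Gaussian ones changes $\E\Phi$ by $O(N^{-1/2}[\Phi]_5)$.
\item[(b)] If $\Phi$ is even, then $|\E\Phi(W)-\E\Phi(\WG)|\le C\Theta(\Phi)+CN^{-1/2}[\Phi]_{11}$.
\item[(c)] Let $X$ be an even function of the same kind with values in $M_n(\C)$, and let $1\le\Lambda\le N^{1/8}$. Suppose that $X(\WG)\prec1$, and that $\sup_B\|DX(W+B)\|\prec\Lambda^{|D|}$ for all Wigner tuples and $|D|\ge1$, where $B$ is small. Then $X(W)\prec\Lambda^{11}$.
\end{enumerate}
\end{lem}

\begin{proof}
Expand as in Lemma \ref{taylor}. Making one vector $w_{ij}$ Gaussian changes $\E\Phi$ by
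\begin{equation}\label{one}
\begin{aligned}
&N^{-3/2}\textstyle\sum c\,\E\partial_{ij}^{(3)}\Phi+N^{-2}\sum c\,\E\partial_{ij}^{(4)}\Phi+O(N^{-5/2}[\Phi]_5),&&i\ne j,\\
&N^{-1}\textstyle\sum c\,\E\partial_{ii}^{(2)}\Phi+O(N^{-3/2}[\Phi]_5),&&i=j,
\end{aligned}
\end{equation}
with boundedly many bounded coefficients $c$. Here the derivatives may be evaluated at $W$ rather than at $W^0$: since $w_{ij}$ is centered, the mean of a third derivative changes by $O(N^{-1}[\Phi]_5)$. Summing over $O(N)$ entries gives (a). All intermediate tuples are Wigner tuples.

For (b) it suffices to show that $\E\partial_{ij}^{(3)}\Phi=O(N^{-1}[\Phi]_{11})$ for $i\ne j$, and then to sum \eqref{one} over all entries. Make row $i$ Gaussian, one entry at a time. At the end the mean is zero, because $\partial_{ij}^{(3)}\Phi$ is odd under the sign change at $i$. By \eqref{one}, the total change is $O(N^{-1}[\Phi]_{11})$ plus $O(N)$ terms of the form $N^{-3/2}c\,\E\partial^{(3)}_{il}\partial^{(3)}_{ij}\Phi$ with $l\ne i,j$. Each of these derivatives is odd under the sign change at $j$. By (a) for row $j$, its mean is $O(N^{-1/2}[\Phi]_{11})$, as required.

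For (c) take $\Phi=(1+\|X\|_2^2)^p$, and let $m$ be the supremum of $\E\Phi$ over Wigner tuples. Since $X(W+B)-X(W)\prec N^{-1/8}$, H\"older's inequality gives $[\Phi]_{11}\le N^\varepsilon\Lambda^{11}m^{1-1/(2p)}$. By (b),
\[
m\le N^\varepsilon+CN^\varepsilon\Lambda^{11}m^{1-1/(2p)} .
\]
Hence $m^{1/(2p)}\le CN^\varepsilon\Lambda^{11}$, and $p,\varepsilon$ are arbitrary.
\end{proof}

We shall often perturb a resolvent. Let $G=(H-z)^{-1}$ and $G'=(H'-z')^{-1}$, with $H,H'$ Hermitian and $\eta=\im z>0$, and put $U=H-z-H'+z'$. Then $G'=G+GUG+GUG'UG$. Since $\|Gv\|^2=\|G^*v\|^2=\eta^{-1}\im\langle v,Gv\rangle$,
\begin{equation}\label{pert}
\max_{i,j}\|G'_{ij}\|\le\Big(1+\frac{\|U\|}\eta+\frac{\|U\|^2}{\eta\,|\im z'|}\Big)\max_{i,j}\|G_{ij}\| .
\end{equation}
Also, by the Neumann series, a bound $\max\|G_{ij}\|\prec\Lambda\le N^{1/8}$ for $G=(L(W)-z)^{-1}$ persists when a small $B$ is added to $W$.

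\begin{prop}\label{apriori}
Let $(L,I)$ satisfy \eqref{H1}, with $I\subset[-K,K]$, and let $G(z)=(L(W)-z)^{-1}$ for a Wigner tuple $W$. Then $\max_{i,j}\|G_{ij}(z)\|\prec1$ for $\re z\in I$ and $1/N\le\im z\le1$. The number of eigenvalues of $L(W)$ in $I$ is $N\mu(I)+O_\prec(1)$.
\end{prop}

\begin{proof}
\textbf{Step 1: Entries.} Fix $\varepsilon\in(0,1)$ and let $\delta=\varepsilon/20$. The bound is trivial at $\eta=\im z=1$. We lower $\eta$ to $N^{-1+\varepsilon}$ in boundedly many steps, each by a factor at most $N^\delta$. At each new value of $\eta$, the previous step and \eqref{pert} give $\max\|G_{ij}\|\prec\Lambda:=N^\delta$.

Let $X=N\eta(\av G-M(z))$. A derivative $DX$ is a bounded sum of terms $\eta\sum_aG_{ai}(\cdots)G_{ja}$, where the middle factor contains $|D|-1$ blocks of $G$. As $\eta\sum_a\|G_{ai}\|^2\le C\|G_{ii}\|$, and likewise for rows, we get $DX\prec\Lambda^{|D|}$, also after a small perturbation. Proposition \ref{law} and Lemma \ref{swap}(c) yield
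\begin{equation}\label{avg}
\av G-M(z)\prec N^{11\delta}(N\eta)^{-1}\le N^{-\varepsilon/4}.
\end{equation}

Let $V=\{i,j\}$ with $i\ne j$. Let $G^V$ be the resolvent with these rows and columns removed, and let $h$ be the block of $L(W)$ in rows $V^c$ and columns $V$. The difference $G-G^V\oplus0$ has rank at most $2n$ and norm at most $2/\eta$. Hence $N^{-1}\|G^V\|_2\prec\psi:=(\Lambda/N\eta)^{1/2}$. The large deviation bound for quadratic forms \cite{BK} says that $h^*G^Vh$ differs from its conditional mean by $O_\prec(N^{-1}\|G^V\|_2)$. So Schur's formula gives
\[
(G_{VV})^{-1}=Q\otimes I_2+O_\prec(\psi),\qquad Q=A_0-z-\cS(\av G).
\]
Since $\Lambda^2\psi\le N^{-\varepsilon/4}$, it follows that $G_{VV}=Q^{-1}\otimes I_2+O_\prec(N^{-\varepsilon/4})$. Averaging the diagonal blocks, we find $G_{ij}=\delta_{ij}\av G+O_\prec(N^{-\varepsilon/4})$. With \eqref{avg} and \eqref{H1}, this gives $\max\|G_{ij}\|\prec1$ and closes the induction. For smaller $\eta\ge1/N$, \eqref{pert} gives the bound $N^\varepsilon$, and $\varepsilon$ is arbitrary.

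\textbf{Step 2: Counting.} Let
\[
X=\frac N\pi\int_I\im\Tr\big(\av G-M\big)(E+i/N)\,dE .
\]
Move the contour to the other three sides of $I\times[1/N,1]$. Proposition \ref{law} then gives $X(\WG)\prec1$. The derivatives of $X$ are polynomials in the blocks of $G$ and $G^*$ at $x+i/N$, $x\in\partial I$. So Lemma \ref{swap}(c) gives $X(W)\prec1$.

The difference between $\frac N\pi\int_I\im\Tr\av G\,dE$ and the number of eigenvalues in $I$ is at most $C\sum_{x\in\partial I}\sum_a(1+N|\lambda_a-x|)^{-1}$. By Step 1 there are $O_\prec(N\eta)$ eigenvalues within $\eta\ge1/N$ of $x$, so this sum is $O_\prec(1)$. The same computation for $N\mu$ gives an error $O(\log N)$.
\end{proof}

\section{Null vectors of free pencils}\label{null}

In this section $l_1,\dots,l_d$ are any operators on a Hilbert space $\mathcal H$ with $l_k^*l_j=\delta_{kj}$, and $s_k=l_k+l_k^*$. For $w=k_1\cdots k_m$ define the Wick product
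\[
U_w=\sum_{p=0}^ml_{k_1}\cdots l_{k_p}\,l^*_{k_{p+1}}\cdots l^*_{k_m}.
\]
The recursion $U_{kw}=s_kU_w-\delta_{kk_1}U_{k_2\cdots k_m}$ shows that the $U_w$ are polynomials in $s$, the same for every $\mathcal H$, and that they span all polynomials. On Fock space $U_w\Omega=e_w$.

\begin{prop}\label{rigid}
Let $L$ be a pencil. Suppose that some matrix $M$ satisfies $M(A_0-\cS(M))=I$, and that the map $R\mapsto M\cS(R)M^*$ has spectral radius at most one. Let $\xi,\xi'\in\C^n\otimes\mathcal H$ satisfy $L(s)\xi=L(s)\xi'=0$, let $A\in M_n(\C)$, and put $g_w=\langle\xi',(A\otimes U_w)\xi\rangle$. If
\begin{equation}\label{half}
\sum_w\frac{|g_w|^2}{1+|w|}<\infty,
\end{equation}
then $g_w=0$ for every $w$.
\end{prop}

\begin{proof}
\textbf{Step 1: Factorization.} With $K_k=MA_k$ we have
\begin{equation}\label{fact}
ML(s)=I+\sum_kK_k^2+\sum_kK_k\otimes s_k=\Big(I+\sum_kK_k\otimes l_k^*\Big)\Big(I+\sum_kK_k\otimes l_k\Big).
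\end{equation}
Choose a basis of $\C^n$ in which the $K_k$ are block upper triangular, with irreducible diagonal blocks. The spectral radius in the hypothesis is $\lim_m(\sum_{|w|=m}\|K_w\|_2^2)^{1/m}$, where $K_w=K_{k_1}\cdots K_{k_m}$. So for each diagonal block $(K_k')$, the map $R\mapsto\sum K_k'RK_k'^*$ has spectral radius $\rho\le1$. It has a nonzero eigenvector $R\ge0$ for $\rho$ \cite{EH}. The range of $R$ is invariant under the $K_k'$, so $R>0$. After conjugating by $R^{1/2}$, each diagonal block satisfies $\sum K_k'K_k'^*\le I$.

\textbf{Step 2: Finite correlation.} Call a subspace of $\mathcal H$ \emph{closed under annihilation} if it is invariant under all $l_k^*$. We claim that the components of $\xi$ lie in such a subspace of finite dimension.

Put $\alpha=(I+\sum K_k\otimes l_k)\xi$, so that $(I+\sum K_k\otimes l_k^*)\alpha=0$. We treat the blocks of $\alpha$ from the last to the first, starting with $\cV=0$. Suppose that the components of the blocks already treated lie in a finite-dimensional $\cV$ closed under annihilation. Let $\beta$ be the next block, projected componentwise onto $\cV^\perp$. Let $T=\sum K_k'\otimes l_k^*$ for the corresponding diagonal block.

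The components of $(I+T)\beta$ lie in $\cV$, so $\langle\beta,(I+T)\beta\rangle=0$. As $TT^*=\sum K_k'K_k'^*\le I$,
\[
\|\beta+T^*\beta\|^2\le2\|\beta\|^2+2\re\langle\beta,T\beta\rangle=0 .
\]
Therefore
\begin{equation}\label{beta}
\beta=-\sum_k(K_k'^*\otimes l_k)\beta,\qquad\text{and so}\qquad l_k^*\beta=-K_k'^*\beta .
\end{equation}
Thus $\cV$ stays closed under annihilation when the components of $\beta$ are added. Once all blocks are treated, the identity $l_k^*\xi=l_k^*\alpha-K_k\xi$ lets us add the components of $\xi$. This proves the claim. We enlarge $\cV$ in the same way for $\xi'$.

On Fock space, looking at the lowest degree in \eqref{beta} gives $\beta=0$ at every stage. Then $\alpha=0$, and $\xi=0$ for the same reason. So
\begin{equation}\label{inj}
L(s)\text{ is injective on }\C^n\otimes\mathcal F .
\end{equation}

\textbf{Step 3: Square summability.} Let $T_k$ be the restriction of $l_k^*$ to $\cV$, and let $\pi_k=\big(\begin{smallmatrix}T_k^*&T_k\\0&T_k\end{smallmatrix}\big)$. For $x,y\in\cV$ we have $\langle x,U_wy\rangle=\langle x\oplus0,\pi_w(y\oplus y)\rangle$. Taking direct sums, we can write $g_w=c^*\pi_wb$ with finite matrices $\pi_k$.

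Restrict to the span of the vectors $\pi_vb$, and then divide by the common kernel of the functionals $c^*\pi_u$. After this reduction there is a finite set of pairs $(u,v)$ such that $\|\pi_w\|_2^2\le C\sum_{(u,v)}|g_{uwv}|^2$ for all $w$. Put $\sigma_m=\sum_{|w|=m}\|\pi_w\|_2^2$. By \eqref{half}, $\sum_{m\ge1}\sigma_m/m<\infty$, so $\sigma_m<1$ for some $m\ge1$. Since $\sigma_{m+m'}\le\sigma_m\sigma_{m'}$, the sequence $\sigma_m$ decays exponentially. Hence $\sum_w|g_w|^2<\infty$.

\textbf{Step 4: Completion.} For a scalar polynomial $Q$ put $\varphi(Q)=\langle\xi',(A\otimes Q(s))\xi\rangle$. By Step 3, we also have $\varphi(Q)=\langle\zeta,Q(s)\Omega\rangle$ with $\zeta=\sum\bar g_we_w\in\mathcal F$.

Let $\mathcal H_0\subset\mathcal H$ be the smallest closed subspace that contains the components of $\xi$ and is invariant under the $s_k$. A bounded operator $\mathcal H_0\to\mathcal F$ that intertwines the $s_k$ sends $\xi$ to a null vector of $L(s)$. By \eqref{inj} the operator is zero. So the projection $0\oplus I$ on $\mathcal H_0\oplus\mathcal F$ lies in the bicommutant of the $s_k$. There is therefore a net of polynomials $Q_\iota$ such that $Q_\iota(s)$ converges strongly to $0$ on $\mathcal H_0$ and to $I$ on $\mathcal F$. The two formulas for $\varphi$ show that $\varphi(QQ_\iota)$ converges both to $0$ and to $\varphi(Q)$. Thus $\varphi=0$.
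\end{proof}

\section{Bulk and edge universality}\label{univ}

\subsection{Smooth observables}

Assume the hypotheses of Theorem \ref{main}, and let $y(W)$ be the vector with coordinates $y_{j,a}=N[\lambda_a(L_j(W))]_{I_j}$. By Kantorovich duality for the metric $\min(1,\|\cdot\|_\infty)$, it is enough to prove
\begin{equation}\label{goal}
\E f(y(W))-\E f(y(\WG))\to0
\end{equation}
for every sequence of real functions $f$ with $|f|\le1$ that are $1$-Lipschitz for $\|\cdot\|_\infty$. A coupling of the two vectors $y$ lifts to the tuples by disintegration.

Fix $\delta\in(0,1)$. Let $\theta$ be smooth and nondecreasing, with $\theta=0$ on $(-\infty,-\delta]$ and $\theta=1$ on $[\delta,\infty)$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Define
\[
n_j(x)=\Tr\theta\big(x-NL_j(W)\big),\qquad
\tilde y_{j,a}=N\min I_j+\int_{NI_j}\chi\big(n_j(x)-a+1\big)\,dx .
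\]
The integrand is $1$ for $x<N\lambda_a-\delta$ and $0$ for $x>N\lambda_a+\delta$. So $\|\tilde y-y\|_\infty\le\delta$. Let $\tilde f$ be the convolution of $f$, in each coordinate, with a fixed smooth probability density on $[-\delta,\delta]$. Then $\|\nabla\tilde f\|_{\ell^1}\le1$, and the partial derivatives of $\tilde f$ of each order are bounded uniformly in $N$. Put $F_0=\tilde f(\tilde y)$, so that $|F_0-f(y)|\le2\delta$.

Let $\mathbb G$ be the group of invertible affine maps of $\mathcal W$ of the form $W_k\mapsto\sum_lt_{kl}W_l+t_kI_N$. The coefficients are real, $t_{kl}=0$ unless $\epsilon_k=\epsilon_l$, and $t_k=0$ unless $\epsilon_k=1$. We call $F$ \emph{admissible} if
\begin{equation}\label{adm}
F(W)=\int_{\mathbb G}F_0(TW)\,\nu(dT),
\end{equation}
where $\nu=\nu_N$ is a signed measure of total variation $O(1)$, supported within $O(1/N)$ of the identity.

Choose $E_j\in I_j$. The transpose $L(W)^t=A_0^t\otimes I+\sum\epsilon_kA_k^t\otimes W_k$ of a pencil is a pencil, with Dyson solution $M(z)^t$. Let
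\[
\mathbf L=\bigoplus_j\Big((L_j-E_j)\oplus(L_j-E_j)^t\Big),
\]
and denote its coefficients by $\mathbf A_k$.

\begin{lem}\label{obs}
An admissible $F$ is bounded and $O(N)$-invariant, and $[F]_\ell\le N^{o(1)}$ for each $\ell$. There are matrices $P_\pm=P_\pm(W)\ge0$ with
\begin{equation}\label{P}
\Tr P_\pm\le C,\qquad\Tr\big(P_\pm\mathbf L(W)^2\big)\le o(1)(1+\|W\|)^2,
\end{equation}
such that for every $N\times N$ matrix $Q$,
\begin{equation}\label{grad}
\frac1N\sum_{i,j}Q_{ij}\,\partial^k_{ji}F(W)=\Tr\big((P_+-P_-)(\mathbf A_k\otimes Q)\big)+O(\|Q\|/N).
\end{equation}
\end{lem}

\begin{proof}
It suffices to treat $F=F_0\circ T$, uniformly in $T$. This is $F_0$ for the pencils $L_j'(W)=L_j(TW)$, whose coefficients differ from those of $L_j$ by $O(1/N)$. We drop the index $j$ where possible.

By Proposition \ref{apriori} and \eqref{pert}, the blocks of $G'=(L'(W+B)-(x+\zeta)/N)^{-1}$ are $O_\prec(|\im\zeta|^{-1})$. This holds simultaneously for $x\in NI$, bounded $\zeta$ and small $B$. Moreover $L'(W+B)$ has $O_\prec(1)$ eigenvalues within $1/N$ of $I$. Indeed, this is true for $L(W)$ by Proposition \ref{apriori} and \eqref{H2}; each endpoint of $I$ has $O_\prec(N\eta)$ eigenvalues within distance $\eta\ge1/N$; the change $L'(W)-L(W)$ is $O_\prec(1/N)$; and $B$ has bounded rank.

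Let $\tilde\theta$ be a compactly supported almost analytic extension of $\theta'(-\,\cdot)$, with $\bar\partial\tilde\theta=O(|\im\zeta|^p)$ for a large $p$. The Helffer--Sj\"ostrand formula \cite{BK} gives, for a first derivative $\partial$,
\[
\partial n(x)=-\frac1\pi\int\bar\partial\tilde\theta(\zeta)\Tr(G'\,\partial L')\,d^2\zeta .
\]
Differentiating further, we get $Dn(x)\prec1$ for $|D|\ge1$, along with deterministic polynomial bounds. These derivatives vanish unless $x$ is within $\delta$ of an eigenvalue of $NL'$, and such $x\in NI$ form a set of measure $O_\prec(1)$. For each $x$, the derivatives of $\chi$ at $n(x)-a+1$ are nonzero for at most one $a$. Therefore $\sum_a|D\tilde y_a|\prec1$. The chain rule gives $DF\prec1$, and hence the bound on $[F]_\ell$.

Let $(\lambda_b,\psi_b)$ be the eigenpairs of the $L_j'(W)$. The derivative of $F$ in a direction $V$ is $N\sum_bc_b\langle\psi_b,(\sum_kA_k'\otimes V_k)\psi_b\rangle$, where
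\[
c_b=\sum_a\partial_a\tilde f\int_{NI}|\chi'|\big(n(x)-a+1\big)\,\theta'(x-N\lambda_b)\,dx .
\]
Since $\sum_b\theta'(x-N\lambda_b)=n'(x)$, we have $\sum_b|c_b|\le\|\nabla\tilde f\|_{\ell^1}\le1$. Also $c_b=0$ unless $|\lambda_b-E|\le|I|+1/N$. The left side of \eqref{grad} corresponds to $V_k=(Q+\epsilon_kQ^t)/N$, and
\[
\langle\psi,(A_k\otimes\epsilon_kQ^t)\psi\rangle=\langle\bar\psi,(\epsilon_kA_k^t\otimes Q)\bar\psi\rangle .
\]
So we can take $P_\pm=\sum_b\max(\pm c_b,0)\,(\psi_b\psi_b^*\oplus\bar\psi_b\bar\psi_b^*)$.
\end{proof}

\subsection{Derivatives along cycles}

For a word $w=k_1\cdots k_m$ with $m\ge1$, put
\[
D_w=\partial^{k_1}_{12}\partial^{k_2}_{23}\cdots\partial^{k_m}_{m1},\qquad\Gamma_w(F)=\E D_wF(W).
\]
Thus $D_k=\partial^k_{11}$ and $D_{kl}=\partial^k_{12}\partial^l_{21}$. For admissible $F$, an injective relabeling of the indices in $D$ changes $\E DF(W)$ by at most $N^{-1/2+o(1)}$. To see this, make all rows concerned Gaussian by Lemma \ref{swap}(a), and permute them. We use this fact without further comment.

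\begin{prop}\label{cycle}
If $F$ is admissible, then $\Gamma_w(F)\to0$ for every $w$, uniformly over Wigner tuples.
\end{prop}

\begin{proof}
Take any sequence of Wigner tuples. It suffices to prove convergence along a subsequence of any given subsequence.

\textbf{Step 1: Paths.} We claim that for every word $w$, possibly empty,
\begin{equation}\label{path}
\frac1N\sum_{i,j}\E\big[U_w(W)_{ij}\,\partial^k_{ji}F\big]=\Gamma_{wk}(F)+o(1).
\end{equation}
First put a monomial $W_{k_1}\cdots W_{k_m}$ in place of $U_w(W)$, and expand over walks from $i$ to $j$. By Lemma \ref{taylor}(a), the walks with $v$ vertices and $q$ distinct edges, loops included, contribute at most $N^{v-1-q+o(1)}$. A further factor $N^{-1/2}$ is gained if some edge is used three or more times. So only walks on trees remain, in which the edges between $i$ and $j$ are used once and all other edges twice.

The shapes of these walks correspond to the noncrossing partial pairings of $\{1,\dots,m\}$ in which no pair encloses a singleton. By Lemma \ref{taylor}(b), a pairing contributes $\Gamma_{w'k}(F)+o(1)$ if paired letters agree, and $o(1)$ otherwise. Here $w'$ is the word formed by the singletons. Expanding $s_k=l_k+l_k^*$ shows that $s_{k_1}\cdots s_{k_m}\Omega=\sum e_{w'}$, summed over exactly the same pairings. By linearity, a polynomial $Q$ gives $\sum_{w'}\langle e_{w'},Q(s)\Omega\rangle\Gamma_{w'k}(F)+o(1)$. For $Q=U_w$ this is \eqref{path}.

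\textbf{Step 2: The limit.} Pass to a subsequence along which the sizes are constant and $\mathbf L$ converges to a pencil $L$, of size $n'$ and with coefficients $A_k$. By \eqref{H1}, we may assume that the Dyson solution $\mathbf M$ of $\mathbf L$ at $i/N$ converges to a matrix $M$. Then $M(A_0-\cS(M))=I$. The imaginary part of \eqref{dyson} gives $\sum_k\mathbf M\mathbf A_k(\im\mathbf M)\mathbf A_k\mathbf M^*\le\im\mathbf M$. As $\im\mathbf M>0$, the corresponding positive map has spectral radius at most one, and this passes to the limit. So $L$ satisfies the hypothesis of Proposition \ref{rigid}.

For polynomials $Q$ with coefficients in $M_{n'}(\C)$, we may assume that $\E\Tr(P_\pm Q(W))$ converges to some $p_\pm(Q)$. By \eqref{strong} and \eqref{P},
\[
p_\pm(Q^*Q)\ge0,\qquad|p_\pm(Q)|\le C\|Q(s)\|,\qquad p_\pm(L^2)=0 .
\]
Thus $p_\pm$ are positive functionals on $M_{n'}(\C)\otimes C^*(s)$. Extend them to positive functionals on $M_{n'}(\C)\otimes C^*(l_1,\dots,l_d)$. The GNS construction gives spaces $\mathcal H_\pm$ as in Sect.~\ref{null} and vectors $\xi_\pm\in\C^{n'}\otimes\mathcal H_\pm$, with $p_\pm(Q)=\langle\xi_\pm,Q(s)\xi_\pm\rangle$ and $L(s)\xi_\pm=0$. Put $\xi=\xi_+\oplus\xi_-$ and $\xi'=\xi_+\oplus(-\xi_-)$. By \eqref{grad} and \eqref{path},
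\begin{equation}\label{limit}
\Gamma_{wk}(F)\longrightarrow\Gamma^\infty_{wk}:=\langle\xi',(A_k\otimes U_w)\xi\rangle .
\end{equation}

\textbf{Step 3: Bessel's inequality.} For $w=k_1\cdots k_m$ with $m\ge3$, let
\[
C_w=\sum_{i_1,\dots,i_m\ \mathrm{distinct}}(W_{k_1})_{i_1i_2}(W_{k_2})_{i_2i_3}\cdots(W_{k_m})_{i_mi_1}.
\]
Lemma \ref{taylor}(b) gives $\E FC_w=\Gamma_w(F)+o(1)$. Two such monomials are orthogonal unless they use the same edges with the same letters. A cycle has $2m$ parametrizations. So different lengths are orthogonal, and $\sum_{w'}|\E C_w\overline{C_{w'}}|\le2m$. The Gram matrix of the variables $C_w/\sqrt{2|w|}$ therefore has norm at most one. Apply Bessel's inequality to finitely many of them and let $N\to\infty$. This gives
\[
\sum_{|w|\ge3}\frac{|\Gamma_w^\infty|^2}{2|w|}\le\sup_N\|F\|_\infty^2<\infty .
\]
By \eqref{limit} and Proposition \ref{rigid}, all $\Gamma^\infty_w$ vanish, including those of length one and two.
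\end{proof}

\subsection{Proof of Theorem \ref{main}}\mbox{}

\textbf{Step 1: Choice of observable.} In \eqref{adm} take a probability measure $\nu$ whose density, in the coordinates $(t_{kl},t_k)$, is a fixed smooth bump centered at the identity and rescaled to width $\delta/N$. By Weyl's inequality,
\begin{equation}\label{approx}
|F(W)-f(y(W))|\le C\delta(1+\|W\|),
\end{equation}
with $C$ independent of $\delta$. Let $(T_t)$ be a fixed one-parameter subgroup of $\mathbb G$, and put $F'(W)=N^{-1}\frac d{dt}F(T_tW)|_{t=0}$. A right translation moves the derivative onto the density of $\nu$, and produces a signed measure of total variation $O(1/\delta)$. So $F'$ is admissible too.

\textbf{Step 2: Two short cycles.} For the generator $W_k\mapsto W_k+tI_N$ we have $F'=(2N)^{-1}\sum_i\partial^k_{ii}F$. For the generator $W_k\mapsto W_k+tW_l$, where $\epsilon_k=\epsilon_l$, we have $F'=(2N)^{-1}\sum_{i,j}(W_l)_{ij}\partial^k_{ji}F$. Apply Proposition \ref{cycle} to $F'$, and use Lemma \ref{taylor} in the second case. Terms with coinciding indices are negligible, including those in which a derivative falls on $(W_l)_{ij}$. We obtain
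\begin{equation}\label{two}
\E\,\partial^{k'}_{11}\partial^k_{22}F\to0,\qquad\E\,\partial^{k'}_{12}\partial^{l'}_{21}\,\partial^l_{34}\partial^k_{43}F\to0\quad(\epsilon_k=\epsilon_l).
\end{equation}
(If $\epsilon_k=-1$, the first derivative is identically zero.)

\textbf{Step 3: Invariant theory.} We show that $\Theta(F)\to0$. By relabeling and Lemma \ref{swap}(a), we may take $(i,j)=(1,2)$ in \eqref{Theta} and assume that the first four rows are Gaussian. Then $B\mapsto\E F(W+B)$, for $B$ supported on the upper left $4\times4$ corner, is $O(4)$-invariant.

Fix letters $k_1,\dots,k_4$. The fourth derivative of this function at $0$ is an invariant multilinear form in matrices $B_1,\dots,B_4$ with $B_a^t=\epsilon_{k_a}B_a$. By the first fundamental theorem for the orthogonal group, it is a linear combination of products of traces, in which each $B_a$ occurs once. We keep one representative of each trace up to rotation and reversal. We omit factors $\Tr B_aB_b$ with $\epsilon_{k_a}\ne\epsilon_{k_b}$, since they vanish identically.

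If all $B_a$ are supported on the edge $\{1,2\}$, traces of odd length vanish. So $\E\partial_{12}^{(4)}F$ is a bounded combination of the coefficients of the terms
\[
\Tr(B_aB_bB_cB_e)\qquad\text{and}\qquad\Tr(B_aB_b)\Tr(B_cB_e).
\]
Place $B_a,B_b,B_c,B_e$ on the consecutive edges of a $4$-cycle. Then only the first term survives, so its coefficient is $\pm\Gamma_w(F)$ with $|w|=4$. Next place $B_a,B_b$ on $\{1,2\}$ and $B_c,B_e$ on $\{3,4\}$. Then only the second term survives, so its coefficient is $\pm\frac14$ times the second quantity in \eqref{two}. All these coefficients tend to zero.

In the same way the second derivative is $c_1\Tr B_1B_2+c_2\Tr B_1\Tr B_2$. Evaluation on the edge $\{1,2\}$ and Proposition \ref{cycle} give $c_1\to0$. Evaluation on two different diagonal entries and \eqref{two} give $c_2\to0$. Hence $\Theta(F)\to0$.

\textbf{Step 4: Completion.} Lemmas \ref{swap}(b) and \ref{obs} now give $\E F(W)-\E F(\WG)\to0$. By \eqref{approx}, the difference in \eqref{goal} has limit superior at most $C\delta$ in absolute value. Since $\delta$ is arbitrary, the theorem follows. \qed

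\section{Miscellany}\label{misc}

\subsection{Crossovers}\label{cross}

\begin{proof}[Proof of Theorem \ref{semi}]
Here $M(z)=m_{\mathrm{sc}}(z)I_n$, where $m_{\mathrm{sc}}$ is the Stieltjes transform of the semicircle law. Since $|m_{\mathrm{sc}}|\le1$, \eqref{H1} holds on $[-3,3]$. By \eqref{strong} and compactness of the set of coefficients, there is $\kappa_N\to0$ such that $\|L(W)\|\le2+\kappa_N$ with probability $1-o(1)$. By Proposition \ref{apriori}, there is $\varrho_N=N^{o(1)}$ such that for any deterministic $x\in[-3,3]$, the number of eigenvalues in $[-3,x]$ differs from $N\mu([-3,x])$ by less than $\varrho_N$ with probability $1-o(1)$. We choose $\kappa_N$ and $\varrho_N$ to work for both $W$ and $\WG$.

For an interval of labels $[a_-,a_+]$, define $x_\pm$ by $N\mu([-3,x_\pm])=a_\pm\pm\varrho_N$. If the right side lies outside $(0,nN)$, take $x_\pm=\pm(2+\kappa_N)$ instead. The interval $[x_-,x_+]$ satisfies \eqref{H2}. With probability $1-o(1)$ it contains the eigenvalues with these labels, in both models. Apply Theorem \ref{main} with one such window for each interval of $\mathcal J$.
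\end{proof}

The hypothesis of Theorem \ref{semi} holds whenever $A_k=t_k\sigma_k$, where the $\sigma_k$ are tensor products of Pauli and identity matrices and $\sum t_k^2=1$. Each of the ten Altland--Zirnbauer ensembles has this form, with index zero in the chiral cases. So does any normalized linear combination of independent ones of the same dimension, with weights depending on $N$.

For example, $t_1W_1+t_2W_2$ with $\epsilon=(1,-1)$ is the Pandey--Mehta ensemble. Theorem \ref{main} gives its universality at a fixed bulk energy, which is not covered by \cite{EZ}. A chiral matrix plus a small Hermitian one gives the massless Wilson Dirac operator. Two independent diagonal blocks joined by a small off-diagonal block give the transition from two superposed spectra to one. Since Theorem \ref{main} allows several pencils, it also gives universality of parametric correlations in all these models.

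\subsection{Polynomials}

A self-adjoint polynomial $P$ with matrix coefficients has a linearization; see \cite{EKN,GHW}. This is a pencil $L=\big(\begin{smallmatrix}a&b^*\\b&Q\end{smallmatrix}\big)$ such that $Q$ has a polynomial inverse and $P=a-b^*Q^{-1}b$. Let $e$ be the projection onto the first block, and let $M_E$ be the Dyson solution of $L-Ee$. No assumption on the factorization or composition of $P$ is made below.

\begin{cor}
Fix $P$, $E$ and $T>0$, and suppose that $\sup_{\eta>0}\|M_E(i\eta)\|<\infty$. Then \eqref{coupling} holds for the eigenvalues of $P(W)$ in the window $[E-T/N,E+T/N]$. For a given $P$, the hypothesis fails for at most finitely many $E$.
\end{cor}

\begin{proof}
Let $x_1,\dots,x_r$ be a $\delta$-net of $[-T,T]$. The pencils $L_j=L-(E+x_j/N)e$, with $I_j=[-1/N,1/N]$, satisfy \eqref{H1} by the analogue of \eqref{pert} on Fock space. Then \eqref{H2} holds as well.

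Suppose that $\|W\|\le3$ and $t$ is small. The Schur complement of $Q(W)+t$ in $L_j(W)+t$ is $P(W)-E-x_j/N+O(t)$. The inertia of $Q(W)+t$ is a constant, because $Q$ is invertible on all of $\mathcal W$. Under the coupling of Theorem \ref{main}, the number of eigenvalues of $P(W)$ below $E+x_j/N$ therefore lies between the Gaussian counts at $E+(x_j\pm o(1))/N$, with probability $1-o(1)$. Letting $\delta\to0$ slowly proves the first claim.

Let $G_0=(L(s)-(E+i\eta)e)^{-1}$. By Schur's formula, $(\mathrm{id}\otimes\omega)G_0$ is a constant plus the Stieltjes transform of a finite matrix measure, and
\[
\eta\|G_0\|_2^2\le C\eta+C\im(\Tr\otimes\,\omega)(eG_0).
\]
So both quantities are bounded on $0<\eta\le1$ for almost every $E$. The resolvent identity behind \eqref{pert} gives $\|M_E(i\eta)-(\mathrm{id}\otimes\omega)G_0\|\le2\eta\|G_0\|_2^2$. Hence the exceptional set has measure zero. It is semialgebraic, since \eqref{dyson} and $\im M>0$ characterize $M$. So it is finite.
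\end{proof}

\subsection{Open questions}

Theorem \ref{main} reduces local statistics to the Gaussian model, but it does not compute them. In particular, explicit forms of the real elliptic crossovers, asked for in \cite[Question 1]{LW}, are not obtained here. We end with three problems that our argument does not settle.

{\bf Question 1}. What is the optimal rate in \eqref{coupling}? The proof of Proposition \ref{cycle} uses compactness and gives none.

{\bf Question 2}. Does a two moment theorem hold on the scale of the true spacing, uniformly in the coefficients, at points where $M$ is unbounded?

{\bf Question 3}. Can the same uniformity be obtained with variance profiles or deterministic $N\times N$ matrices? Our reduction to cycles uses the $O(N)$-invariance of the observable.

\end{document}
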